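# Geometric finiteness for Kähler manifolds with a convex end

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Kähler manifold of pinched negative curvature and complex dimension at least two is geometrically finite as soon as its thick part has one convex end. For quotients of the complex ball this establishes a conjecture of Kapovich, which includes the two-dimensional case of Burns' theorem.

**Primary MSC Classification.** 32Q05, 22E40, 53C55, 20F65.

## 1 Introduction

Let $X$ be a complete, simply connected Riemannian manifold whose sectional curvature lies in $[-\kappa^2,-1]$. Let $\Gamma$ be a non-elementary, torsion-free, discrete group of isometries of $X$, and $M=X/\Gamma$. The sphere at infinity splits into the limit set $\Lambda$ of $\Gamma$ and its complement $\Omega$, the *domain of discontinuity*. The *convex core* $C\subset M$ is the quotient by $\Gamma$ of the closed convex hull of $\Lambda$. The group $\Gamma$ is *geometrically finite* if $C$ meets the thick part of $M$ in a compact set. Our main example is the complex hyperbolic space $X=\mathbf H^n_{\mathbb C}$, with curvature in $[-4,-1]$.

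**Convex ends.** The thick part $M_{\rm thick}$ *has a convex end* if, for some compact set $K\subset M$, one of the unbounded components of $M_{\rm thick}\setminus K$ misses $C$. This happens for instance when $\Omega/\Gamma$ has a compact component. The condition concerns a single end, and in real hyperbolic geometry it does not control the others.

*Example.* A singly degenerate closed surface group acting on $\mathbf H^3_{\mathbb R}$ without parabolics has compact quotient $\Omega/\Gamma$, but its convex core has infinite volume [1]. A quasi-Fuchsian group is geometrically finite, but its domain of discontinuity is disconnected.

**Main results.** We show that neither phenomenon occurs in Kähler geometry beyond complex dimension one.

**Theorem 1.1** (see Theorem 4.5). *Let $X$ be a complete, simply connected Kähler manifold of complex dimension $n\geq 2$ with pinched negative curvature. Let $\Gamma$ be a non-elementary, torsion-free, discrete group of holomorphic isometries of $X$. If the thick part of $X/\Gamma$ has a convex end, then $\Gamma$ is geometrically finite and $\Omega$ is connected.*

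*Remark.* Suppose that $X=\mathbf H^n_{\mathbb C}$. When $n\geq 3$ and $\Omega/\Gamma$ has a compact component, geometric finiteness is a theorem of Burns, a proof of which was published by Napier and Ramachandran [13]. See also Ramachandran's appendix to [9]. Kapovich conjectured in [9] that the statement holds for every $n\geq2$ and every convex end of the thick part, so that the end may be adjacent to cusps. Theorem 1.1 proves this conjecture. To our knowledge, both the case $n=2$ and the case of ends adjacent to cusps are new. Note that $\Gamma$ is not assumed to be finitely generated.

**Corollary 1.2** (see Corollary 4.6). *Let $\Gamma$ be a non-elementary, torsion-free, discrete subgroup of ${\rm PU}(2,1)$. If $\Omega/\Gamma$ has a compact component, then $\Gamma$ is geometrically finite and $\Omega$ is connected.*

*Remark.* Dimension two is special because a compact strictly pseudoconvex CR manifold of real dimension three need not be embeddable. Marinescu and Yeganefar [11] related the embeddability of such a component to the finiteness of the volume of $M$ outside the corresponding end. Our argument does not involve embeddability.

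Theorem 1.1 comes from a volume estimate. We call a component $E$ of $M\setminus C$ a *funnel*. Its *collar* of width $r$ is
$$E_r=\{x\in E : d(x,C)\leq r\}.$$

**Theorem 1.3** (see Theorem 3.4). *Let $X$ and $\Gamma$ be as in the first two sentences of Theorem 1.1. For every funnel $E$ and every $r>0$,*
$$\operatorname{vol}(M\setminus E)\leq \frac{\operatorname{vol}(E_r)}{\cosh^{2n}(r)-1}.$$

The left-hand side counts the convex core and all the other funnels. As a consequence, a single collar also controls the critical exponent $\delta_\Gamma$ of $\Gamma$.

**Corollary 1.4** (see Corollary 4.7). *For every $n\geq2$ there is $c>0$ with the following property. If $\Gamma\subset{\rm PU}(n,1)$ is non-elementary, torsion-free and discrete, and $E$ is a funnel, then*
$$\delta_\Gamma\leq\max\left\{n,\ 2n-\frac{c}{\operatorname{vol}(E_1)^2}\right\}.$$

*Remark.* In quaternionic hyperbolic spaces, Corlette proved a uniform gap below the critical exponent of lattices [3]. Dey and Liu showed that there is no such gap for general discrete subgroups of ${\rm PU}(2,1)$ or ${\rm PU}(3,1)$ [4]. Corollary 1.4 does not decide whether a uniform gap exists among geometrically finite groups.

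**Domains in Kähler manifolds.** The analytic ingredient requires no curvature assumption. Let $D$ be a smooth domain in a Kähler manifold. The *Levi mean curvature* $H$ of $\partial D$ is the trace of its second fundamental form along the complex tangent space. It is positive when $D$ is strictly pseudoconvex.

**Theorem 1.5** (see Theorem 2.3). *Let $M$ be a complete, connected Kähler manifold of complex dimension $n\geq2$. Let $D\neq M$ be a closed domain with smooth boundary such that $H>0$. Then*
$$\operatorname{vol}(D)\leq\frac{n-1}{n}\int_{\partial D}\frac 1H .$$

*Remark.* For compact $D$ this inequality is known, see Martino–Montanari [12] for domains in $\mathbb C^n$ and Wang [18] for Kähler manifolds. It is a complex counterpart of the inequality that Ros [16] deduced from Reilly's formula [14]. Our contribution is to remove every hypothesis on $D$ at infinity. Finiteness of the volume then becomes part of the conclusion.

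**Strategy.** In the compact case one solves $\Delta f=1$ with Dirichlet boundary conditions and applies an integral formula to $f$. If $D$ has infinite volume, the integrals in this formula diverge. We use the formula only for compactly supported functions and argue by duality. This produces a harmonic function $v\in L^2(D)$ which equals $1$ on $\partial D$ and whose norm satisfies the desired bound. A cut-off argument then shows that $v$ is constant. This last step is a relative of the proof by Gromov [6] and Li [10] that harmonic functions of finite energy on complete Kähler manifolds are pluriharmonic.

In Section 3 we apply Theorem 1.5 to smooth approximations of the neighborhoods of a convex set. In Section 4 we prove that the collars of a convex end have finite volume. The difficulty there is that the adjacent cusps are not known to be bounded.

## 2 Domains in complete Kähler manifolds

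**Notations and vocabulary.** In this section $(M,g,J)$ is a complete, connected Kähler manifold of complex dimension $n\geq2$, with Kähler form $\omega=g(J\cdot,\cdot)$. Functions are real valued and $\Delta=\operatorname{div}\nabla$. We set $d^cf=-df\circ J$, so that
$$dd^cf(w,Jw)=\nabla^2f(w,w)+\nabla^2f(Jw,Jw).$$
Let $\Theta=\omega^{n-2}/(n-2)!$. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $dd^cf$ with respect to $\omega$, then $\Delta f=\sum\lambda_i$. Writing $|dd^cf|^2=\sum\lambda_i^2$, we have
$$(dd^cf)^2\wedge\Theta=\left[(\Delta f)^2-|dd^cf|^2\right]d{\rm vol},\qquad |dd^cf|^2\geq\frac1n(\Delta f)^2. \tag{1}$$

A *domain* is a non-empty closed subset $D\neq M$ which is a smooth codimension zero submanifold with boundary. Since $M$ is connected, every component of $D$ meets $\partial D$. Smooth functions on $D$ are smooth up to the boundary, and their supports may meet $\partial D$.

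We write $\nu$ for the outward unit normal and $f_\nu$ for the normal derivative of $f$. The second fundamental form is ${\rm II}(w,w)=g(\nabla_w\nu,w)$. The function $H$ is its trace on $T\partial D\cap JT\partial D$, a space of real dimension $2n-2$.

### 2.1 An integral formula

The next identity is a localized form of the one used in [12, 18].

**Lemma 2.1.** *Let $f$ and $\theta$ be smooth functions on a domain $D$. Assume that $f$ vanishes on $\partial D$ and that $\theta$ has compact support. Then*
$$\int_{\partial D}\theta Hf_\nu^2=\int_D\theta\left[(\Delta f)^2-|dd^cf|^2\right]+\int_Dd\theta\wedge d^cf\wedge dd^cf\wedge\Theta .$$

*Proof.* We apply Stokes' theorem to $\theta\, d^cf\wedge dd^cf\wedge\Theta$. Since $\Theta$ is closed, (1) shows that the integral of its differential is the right-hand side.

Consider the $1$-form $\eta=g(J\nu,\cdot)$ on $\partial D$. As $\nabla f=f_\nu\nu$ along $\partial D$, the pull-back of $d^cf$ to $\partial D$ is $f_\nu\eta$. Hence the pull-back of $d^cf\wedge dd^cf$ is $f_\nu^2\,\eta\wedge d\eta$. Since $J$ is parallel, every $w\in\ker\eta$ satisfies
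$$d\eta(w,Jw)={\rm II}(w,w)+{\rm II}(Jw,Jw).$$
Evaluating on a positive orthonormal frame $(J\nu,e_1,Je_1,\dots,e_{n-1},Je_{n-1})$, we see that $\eta\wedge d\eta\wedge\Theta$ is $H$ times the area form. ∎

The last integrand in Lemma 2.1 is bounded in absolute value by $a|\nabla\theta||\nabla f||dd^cf|$, where $a$ only depends on $n$.

Let $\mathcal F$ be the space of smooth, compactly supported functions on $D$ that vanish on $\partial D$. Given $f\in\mathcal F$, choose $\theta=1$ near its support. Lemma 2.1 and (1) give
$$\int_{\partial D}Hf_\nu^2\leq\frac{n-1}n\int_D(\Delta f)^2,\qquad\forall f\in\mathcal F. \tag{2}$$

### 2.2 The volume inequality

We first record a standard regularity statement.

**Lemma 2.2.** *Let $h$ be square integrable on every compact subset of $D$. Assume that $\int_Dh\,\Delta f=0$ for all $f\in\mathcal F$. Then $h$ is smooth on $D$, harmonic, and vanishes on $\partial D$.*

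*Proof.* In the interior this is Weyl's lemma. Let $x\in\partial D$. Choose a compact domain $U\subset D$ which is a neighborhood of $x$ in $D$. Choose a smooth function $\theta$, equal to $1$ near $x$, whose support lies in the interior of $U$ relative to $D$.

If $\varphi\in C^\infty(U)$ vanishes on $\partial U$, then $\theta\varphi\in\mathcal F$. Thus
$$\int_U\theta h\,\Delta\varphi=-\int_Uh\left[2g(\nabla\theta,\nabla\varphi)+\varphi\Delta\theta\right].$$
The right-hand side is a continuous functional of $\varphi\in H^1_0(U)$. So there is $w\in H_0^1(U)$ for which it equals $-\int_Ug(\nabla w,\nabla\varphi)=\int_Uw\,\Delta\varphi$.

Every smooth function on $U$ has the form $\Delta\varphi$ with $\varphi$ as above. Therefore $\theta h=w$. Near $x$, the function $h$ is thus an $H^1$ solution of Laplace's equation with zero boundary values, and boundary regularity applies. ∎

**Theorem 2.3.** *Let $D$ be a domain such that $H>0$. Then*
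$$\operatorname{vol}(D)\leq\frac{n-1}n\int_{\partial D}\frac1H.$$

*Proof.* We can assume that $I=\int_{\partial D}1/H$ is finite. Write $\|\cdot\|$ for the norm of $L^2(D)$. Let $f\in\mathcal F$. The divergence theorem, the Cauchy–Schwarz inequality and (2) yield
$$\left|\int_D\Delta f\right|^2=\left|\int_{\partial D}f_\nu\right|^2\leq I\int_{\partial D}Hf_\nu^2\leq\frac{n-1}n\,I\,\|\Delta f\|^2 .$$
Hence integration is a bounded functional on the subspace $\Delta\mathcal F$ of $L^2(D)$. By the Riesz representation theorem there is $v\in L^2(D)$ such that
$$\|v\|^2\leq\frac{n-1}n\,I\qquad\text{and}\qquad\int_D(1-v)\Delta f=0,\quad\forall f\in\mathcal F. \tag{3}$$
According to Lemma 2.2, the function $h=1-v$ is smooth, harmonic, and vanishes on $\partial D$.

**Claim.** *The function $h$ is identically zero.*

Let $\chi\colon M\to[0,1]$ be smooth and compactly supported, with $|\nabla\chi|\leq\epsilon$. Set
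$$\mathcal E=\int_D\chi^2|\nabla h|^2<\infty .$$
We apply Lemma 2.1 with $f=h$ and $\theta=\chi^4$. Since $-s^2+4ast\leq4a^2t^2$, we get
$$\int_{\partial D}\chi^4Hh_\nu^2\leq\int_D\left[-\chi^4|dd^ch|^2+4a\epsilon\chi^3|\nabla h||dd^ch|\right]\leq4a^2\epsilon^2\mathcal E .$$
By the Cauchy–Schwarz inequality,
$$\int_{\partial D}\chi^2|h_\nu|\leq2a\epsilon\sqrt{I\mathcal E}. \tag{4}$$

We now integrate $\operatorname{div}(\chi^2v\nabla v)$ over $D$. Recall that $v$ is harmonic, equals $1$ on $\partial D$, and satisfies $\nabla v=-\nabla h$. With (4) we obtain
$$\mathcal E=\int_{\partial D}\chi^2v_\nu-2\int_D\chi v\,g(\nabla\chi,\nabla v)\leq2\epsilon\left(a\sqrt I+\|v\|\right)\sqrt{\mathcal E}.$$
Thus $\mathcal E\leq4\epsilon^2(a\sqrt I+\|v\|)^2$.

As $M$ is complete, we can take $\chi=1$ on any given compact set, with $\epsilon$ arbitrarily small. Therefore $\nabla h=0$. Every component of $D$ meets $\partial D$, where $h$ vanishes, so the claim follows.

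Consequently $v=1$, and the first part of (3) is the announced inequality. ∎

## 3 Convex subsets

In this section $X$ is a complete, simply connected Kähler manifold of complex dimension $n\geq2$, with sectional curvature at most $-1$. No lower bound is needed. The group $\Gamma$ acts freely and properly on $X$ by holomorphic isometries, and $M=X/\Gamma$.

We fix a non-empty, closed, convex, $\Gamma$-invariant subset $Y\subset X$ and let $C=Y/\Gamma$. It need not be the convex core. Funnels and collars are defined from $C$ as in the introduction.

### 3.1 The distance function

Let $\tau$ be the distance to $Y$ and $\pi\colon X\to Y$ the nearest point projection. We keep the same letters for the induced maps on $M$. If $y\notin Y$, the ray from $\pi(y)$ through $y$ is called a *normal ray*. Along it $\pi$ is constant and $\tau$ is the arc length. In particular $\tau$ is unbounded on each funnel.

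Outside $Y$ the function $\tau$ has a locally Lipschitz gradient of norm one [17]. We recall the proof of the following classical comparison.

**Lemma 3.1.** *Almost everywhere outside $Y$, we have $\nabla^2\tau\geq\tanh(\tau)\,(g-d\tau^2)$.*

*Proof.* Let $[x,y]$ be a geodesic of length $2t$ with midpoint $m$. We claim that
$$2\cosh(t)\sinh\tau(m)\leq\sinh\tau(x)+\sinh\tau(y). \tag{5}$$

Suppose first that $X$ is the real hyperbolic plane, in the hyperboloid model. Then $\sinh\tau$ is a supremum of linear forms and $x+y=2\cosh(t)m$, so (5) holds.

In general, Reshetnyak's theorem [15] provides a convex quadrilateral in the hyperbolic plane and a $1$-Lipschitz map from it to $X$ which sends its sides isometrically onto those of the quadrilateral $(x,y,\pi(y),\pi(x))$. Consider the distance to the side corresponding to $[\pi(x),\pi(y)]$. It is at least $\tau(m)$ at the point corresponding to $m$. It is at most $\tau(x)$ and $\tau(y)$ at the points corresponding to $x$ and $y$. Hence (5) follows from the planar case.

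At a point where $\tau$ is twice differentiable, (5) gives $\nabla^2\sinh\tau\geq\sinh(\tau)g$, which is the statement. ∎

We now smooth $\tau$, in the manner of Greene and Wu [5].

**Lemma 3.2.** *Let $E$ be a funnel and $\epsilon>0$. There is a smooth function $u\colon E\to\mathbb R$ such that*
$$|u-\tau|\leq\epsilon,\qquad|\nabla u-\nabla\tau|\leq\epsilon,\qquad\nabla^2u\geq\tanh(\tau)\,(g-d\tau^2)-\epsilon g .$$

*Proof.* Let $Q=\tanh(\tau)(g-d\tau^2)$. Choose a locally finite partition of unity $(\theta_j)_{j\geq1}$ on $E$, each $\theta_j$ being compactly supported in a chart.

In such a chart, Lemma 3.1 bounds the matrix of second partial derivatives of $\tau$ from below by a continuous matrix, which involves only $Q$, $d\tau$ and the Christoffel symbols. Hence mollification gives smooth functions $u_j$ which, on the support of $\theta_j$, are arbitrarily $C^1$-close to $\tau$ and satisfy $\nabla^2u_j\geq Q-\epsilon g/2$.

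Let $u=\sum\theta_ju_j$. Since $\sum\theta_j=1$,
$$\nabla^2u=\sum_j\theta_j\nabla^2u_j+\sum_j\left[d\theta_j\otimes d(u_j-\tau)+d(u_j-\tau)\otimes d\theta_j+(u_j-\tau)\nabla^2\theta_j\right].$$
It suffices to choose $u_j$ so that the $j$-th bracket and the $C^1$-norm of $\theta_j(u_j-\tau)$ are bounded by $2^{-j-1}\epsilon$. ∎

### 3.2 Volume of collars

Fix a funnel $E$. For $r\geq0$ we let
$$V(r)=\operatorname{vol}(M\setminus E)+\operatorname{vol}(E_r)\in[0,\infty].$$

**Lemma 3.3.** *If $0<r<s$, then $2n\tanh(r)\,(s-r)\,V(r)\leq\operatorname{vol}(E_s\setminus E_r)$.*

*Proof.* Let $\epsilon>0$ with $2\epsilon<\min\{s-r,\tanh r\}$, and let $u$ be given by Lemma 3.2. Note that $u$ has no critical point. For $t\in(r+\epsilon,s-\epsilon)$, set
$$D_t=(M\setminus E)\cup\{x\in E:u(x)\leq t\}.$$
This is a domain containing $(M\setminus E)\cup E_r$. Its boundary is the level set $\{u=t\}$, which lies in $E_s\setminus E_r$.

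A unit vector $w$ tangent to $\partial D_t$ satisfies $|d\tau(w)|\leq\epsilon$. Therefore
$${\rm II}(w,w)=\frac{\nabla^2u(w,w)}{|\nabla u|}\geq k,\qquad\text{where}\quad k=\frac{\tanh(r)-2\epsilon}{1+\epsilon}>0 .$$
Hence $H\geq(2n-2)k$, and Theorem 2.3 gives
$$2nk\,V(r)\leq 2nk\operatorname{vol}(D_t)\leq\operatorname{area}(\partial D_t).$$
We integrate over $t$. By the coarea formula,
$$2nk\,(s-r-2\epsilon)\,V(r)\leq(1+\epsilon)\operatorname{vol}(E_s\setminus E_r).$$
We conclude by letting $\epsilon$ tend to zero. ∎

**Theorem 3.4.** *The function $r\mapsto V(r)/\cosh^{2n}(r)$ is non-decreasing on $[0,\infty)$. Moreover, for every $r>0$,*
$$\operatorname{vol}(M\setminus E)\leq\frac{\operatorname{vol}(E_r)}{\cosh^{2n}(r)-1}.$$

*Proof.* Let $0<r<s$. By Lemma 3.3,
$$V(s)\geq\left[1+2n\tanh(r)(s-r)\right]V(r).$$
Applying this along finer and finer subdivisions of $[r,s]$, we get
$$V(s)\geq\exp\left(2n\int_r^s\tanh t\,dt\right)V(r)=\frac{\cosh^{2n}(s)}{\cosh^{2n}(r)}\,V(r).$$
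Since $V(0)\leq V(r)$, the inequality extends to $r=0$.

For the second assertion we can assume that $\operatorname{vol}(E_r)$ is finite. Lemma 3.3, applied to $r/2$ and $r$, shows that $V(0)$ is finite. We may then subtract $V(0)$ from both sides of
$$\cosh^{2n}(r)V(0)\leq V(0)+\operatorname{vol}(E_r).\qquad∎$$

*Remark.* The exponent $2n$ in the first assertion is optimal. Suppose that $Y$ is a complex hyperplane of $\mathbf H^n_{\mathbb C}$ on which $\Gamma$ acts cocompactly. Then $V(r)$ is proportional to $\cosh^{2n}(r)-1$.

**Corollary 3.5.** *If $\operatorname{vol}(E_r)$ is finite for some funnel $E$ and some $r>0$, then $X\setminus Y$ is connected.*

*Proof.* Observe first that every funnel has infinite volume. Otherwise, by Theorem 3.4, the associated function $V$ would be bounded and would also grow at least like $\cosh^{2n}$.

Let $\tilde E$ be a component of the preimage of $E$ in $X$, and $\Gamma_0$ its stabilizer. We work in $M_0=X/\Gamma_0$, with the same convex set $Y$. The covering $M_0\to M$ maps the funnel $E'=\tilde E/\Gamma_0$ isometrically onto $E$ and preserves $\tau$. By Theorem 3.4, the set $M_0\setminus E'$ has finite volume, so it contains no funnel. The preimage of $E'$ in $X$ is $\tilde E$. Hence $X\setminus Y=\tilde E$. ∎

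## 4 Convex ends

We keep the notations of Section 3. We assume in addition that the curvature of $X$ is at least $-\kappa^2$, that $\Gamma$ is non-elementary, and that $Y$ is the closed convex hull of $\Lambda$. Thus $C$ is the convex core.

### 4.1 Thick and thin parts

Fix $\varepsilon>0$ smaller than the Margulis constant. A point $x\in X$ is *thin* if $d(x,\gamma x)<\varepsilon$ for some $\gamma\in\Gamma\setminus\{1\}$, and *thick* otherwise. We use the same words for points of $M$.

The thin points form an open set. A compact subset of $X$ meets only finitely many of its components, because the action is proper and each set $\{x: d(x,\gamma x)<\varepsilon\}$ is convex. We use the following results from Bowditch [2].

- **(B1)** There is $\sigma\geq0$ such that each point of $Y$ is $\sigma$-close to a geodesic with both endpoints in $\Lambda$. In particular, the ideal boundary of $Y$ is $\Lambda$.
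- **(B2)** Each component $T$ of the thin set of $X$ is a *tube* or a *cusp region*. A tube has bounded image in $M$. A cusp region accumulates at a single point $p$ at infinity, which is fixed by a parabolic element of $\Gamma$ preserving the horospheres centered at $p$.
- **(B3)** The group $\Gamma$ is geometrically finite if and only if the $r$-neighborhood of $C$ has finite volume for some $r>0$.

The endpoints of the normal rays define an equivariant homeomorphism from the level set $\{\tau=1\}\subset X$ onto $\Omega$. Thus $X\setminus Y$ is equivariantly homeomorphic to $\Omega\times(0,\infty)$, the second coordinate being $\tau$.

The *base* of a funnel $E$ is the set $\pi(E)\subset C$. The collar $E_r$ lies in its $r$-neighborhood.

**Lemma 4.1.** *If the thick part of $M$ has a convex end, then there is a funnel $E$ such that $\pi(E)\cap M_{\rm thick}$ is bounded.*

*Proof.* Let $K\subset M$ be compact, and let $U$ be an unbounded component of $M_{\rm thick}\setminus K$ which misses $C$. It lies in a funnel $E$. For $y\in E$ and $t\geq0$, denote by $y_t$ the point at distance $t$ beyond $y$ on its normal ray.

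We make two observations.

1. The projection of $X$ onto a closed neighborhood of $Y$, or onto $Y$ itself, is equivariant and $1$-Lipschitz. Hence a normal ray remains thick after any thick point.
2. The projection onto a convex set divides lengths by at least $\cosh s$ at distance $s$ or more from this set. So if $y_t$ is thin and $t>\varepsilon$, some non-trivial element moves a lift of $y$ by at most $\varepsilon/\cosh(t-\varepsilon)$. Hence $y\mapsto y_t$ sends any compact subset of $E$ into $M_{\rm thick}$ for large $t$.

Choose $o\in C$ and $R>0$ such that $K\subset B(o,R)$. Let $W$ be the set of thick points $y\in E$ with $d(o,y)>2R$. If $y_t\in K$, then $t\leq\tau(y_t)\leq R$, and so $d(o,y)\leq2R$. Therefore, for $y\in W$, the ray $(y_t)$ lies in $M_{\rm thick}\setminus K$.

Two points of $W$ are joined by a path in $E$. For large $t$, the image of this path under $y\mapsto y_t$ is thick and misses $K$. Thus $W$ lies in a single component of $M_{\rm thick}\setminus K$. Since $U$ is unbounded, it meets $W$, hence $W\subset U$.

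Suppose that $x\in\pi(E)$ is thick and $d(o,x)>2R$. A normal ray from $x$ into $E$ is thick, misses $K$ for the same reason as above, and enters $W$. Hence $x\in U$, which is impossible because $x\in C$. ∎

### 4.2 The base of a funnel

Let $\tilde E$ be a component of $X\setminus Y$ and $Z=\pi(\tilde E)$. The set $Z$ is path connected.

Let $p\in\Lambda$, and let $b$ be a Busemann function at $p$, decreasing towards $p$. By Heintze and Im Hof [8], it is of class $C^2$ and
$$g-db^2\leq\nabla^2b\leq\kappa(g-db^2).$$
Hence the flow $\phi_t$ of $\nabla b$ multiplies lengths by at most $e^{\kappa t}$ for $t\geq0$. Moreover $\nabla^2e^b\geq e^bg$. So every unit speed geodesic $c$ with $(b\circ c)'(0)\geq0$ satisfies
$$b(c(t))\geq b(c(0))+\ln\cosh t,\qquad\forall t\geq0. \tag{6}$$

The next lemma says that one can always move away from $p$ at a definite speed without leaving $Z$.

**Lemma 4.2.** *There is $L\geq1$, depending only on $\kappa$ and $\sigma$, with the following property. Every $x\in Z$ is joined by a path in $Z$ of length at most $L$ to a point $x'$ such that $b(x')\geq b(x)+1$.*

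*Proof.* Choose $R>1$ with $\ln\cosh R\geq\sigma+2$. Let $y\in\tilde E$ be at distance $R$ from $x$ on a normal ray issued from $x$. The ray $[x,p)$ lies in $Y$, so it makes an angle at least $\pi/2$ with $[x,y]$. By (6), $b(y)\geq b(x)+2$.

According to (B1), the point $x$ is $\sigma$-close to a point on a complete geodesic contained in $Y$. From there we follow this geodesic for time $R$, in a direction where the derivative of $b$ is non-negative. By (6) we reach a point $z\in Y$ with
$$d(x,z)\leq R+\sigma\qquad\text{and}\qquad b(z)\geq b(x)+2.$$

Let $\ell=2R+\sigma$, so that $d(y,z)\leq\ell$. Consider the path which follows the flow from $y$ to $\phi_\ell(y)$, runs along $\phi_\ell([y,z])$, and follows the flow back to $z$. Its length is at most $2\ell+\ell e^{\kappa\ell}$, and $b\geq b(x)+2$ along it.

Since $\tau(y)>1$ and $\tau(z)=0$, this path has a first point $y'$ where $\tau=1$. Up to $y'$ it stays in $\tilde E$. The image of this initial part under the $1$-Lipschitz map $\pi$ is a path in $Z$ from $x$ to $x'=\pi(y')$. Finally $b(x')\geq b(y')-1\geq b(x)+1$. ∎

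**Lemma 4.3.** *Let $c$ be a geodesic ray converging to the point at infinity of a cusp region. For every $R\geq0$, the image in $M$ of the $R$-neighborhood of $c$ has finite volume.*

*Proof.* Let $\gamma$ be a parabolic element as in (B2). There is $A>0$ such that $d(c(t),\gamma c(t))\leq Ae^{-t}$ for all $t\geq0$.

Let $j\in\mathbb N$. The elements $\gamma^i$ with $0\leq i\leq e^j/A$ move $c(j)$ by at most $1$. Thus every point in the image of $B(c(j),R+1)$ has at least $e^j/A$ preimages in $B(c(j),R+2)$. The volume of this image is therefore at most
$$Ae^{-j}\operatorname{vol}B(c(j),R+2).$$
The volumes of these balls are bounded, thanks to the lower curvature bound. We conclude by summing over $j$. ∎

**Proposition 4.4.** *Let $E$ be a funnel such that $\pi(E)\cap M_{\rm thick}$ is bounded. Then every collar $E_r$ has finite volume.*

*Proof.* Let $\tilde E$ be a component of the preimage of $E$, and $Z=\pi(\tilde E)$. There is a closed ball $K\subset X$, with center $o$ and radius $R_0$, such that all thick points of $Z$ lie in $\Gamma K$. Let $T_1,\dots,T_m$ be the components of the thin set whose closures meet $K$. When $T_i$ is a cusp region, write $p_i$ for its point at infinity.

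The boundary points of a thin component are thick. So any thin component whose boundary meets $Z$ is a translate of some $T_i$.

If $Z$ is contained in a tube, then $\pi(E)$ is bounded and there is nothing to prove. Otherwise, $Z$ being connected, it meets the boundary of each tube that it intersects. Hence the points of $Z$ that are thick or lie in tubes have bounded image in $M$.

**Claim.** *There is $R\geq0$ such that every point of $Z$ lying in a cusp region is $R$-close to a translate of one of the rays $[o,p_i)$.*

Let $x\in Z$ belong to a cusp region $T$ with point at infinity $p$. Iterating Lemma 4.2, we build a path in $Z$ through points $x_0=x,x_1,x_2,\dots$ For $j>0$, let $x_{-j}$ be the point of $[x,p)$ at distance $j$ from $x$. Since $b$ is $1$-Lipschitz,
$$|i-j|\leq d(x_i,x_j)\leq L|i-j|,\qquad\forall i,j\in\mathbb Z .$$
Thus $(x_j)$ is a quasi-geodesic from $p$ to another point at infinity.

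By (B2) our path leaves $T$. Let $k\in Z\cap\partial T$ be its first exit point. There is $j\geq0$ with $d(k,x_j)\leq L$. By stability of quasi-geodesics, $x$ is $L'$-close to $[x_j,p)$, where $L'$ only depends on $L$. Hence $x$ is $(L'+L)$-close to $[k,p)$.

Choose $\gamma\in\Gamma$ with $k\in\gamma K$. Then $T=\gamma T_i$ and $p=\gamma p_i$ for some $i$. Consequently $x$ is $(L'+L+R_0)$-close to $\gamma[o,p_i)$, which proves the claim.

It follows that $E_r$ is covered by a bounded set and the images of bounded neighborhoods of the finitely many rays $[o,p_i)$. By Lemma 4.3 its volume is finite. ∎

### 4.3 Applications

**Theorem 4.5.** *Assume that $\Omega$ is non-empty. The following are equivalent.*

1. *The thick part of $M$ has a convex end.*
2. *There are a funnel $E$ and $r>0$ such that $E_r$ has finite volume.*
3. *The group $\Gamma$ is geometrically finite.*

*When they hold, $\Omega$ is connected.*

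*Proof.* Lemma 4.1 and Proposition 4.4 show that the first condition implies the second.

Assume the second condition. By Theorem 3.4, the set $(M\setminus E)\cup E_r$ has finite volume. It contains the $r$-neighborhood of $C$, so $\Gamma$ is geometrically finite by (B3). By Corollary 3.5, the set $X\setminus Y$ is connected, hence so is $\Omega$.

Assume the third condition. Then $K=C\cap M_{\rm thick}$ is compact. A normal ray is eventually thick, as we saw in the proof of Lemma 4.1. The component of $M_{\rm thick}\setminus K$ containing its tail is unbounded and misses $C$. ∎

The existence of a convex end forces $M\neq C$, hence $\Omega\neq\emptyset$. Thus Theorem 4.5 contains Theorem 1.1.

**Corollary 4.6.** *If $\Omega/\Gamma$ has a compact component, then $\Gamma$ is geometrically finite and $\Omega$ is connected.*

*Proof.* Such a component corresponds to a funnel $E$ in which the level set $\{\tau=1\}$ is compact. Then $E_1$ is bounded, and Theorem 4.5 applies. ∎

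**Corollary 4.7.** *Assume that $X=\mathbf H^n_{\mathbb C}$. There is $c>0$, depending only on $n$, such that for every funnel $E$,*
$$\delta_\Gamma\leq\max\left\{n,\ 2n-\frac c{\operatorname{vol}(E_1)^2}\right\}.$$

*Proof.* We always have $\delta_\Gamma\leq2n$. So we can assume that $\delta_\Gamma>n$ and that $\operatorname{vol}(E_1)$ is finite. Then $M$ is geometrically finite and has infinite volume. Since $\cosh^{2n}(1)>2$, Theorem 3.4 shows that the $1$-neighborhood $C_1$ of $C$ has volume at most $2\operatorname{vol}(E_1)$.

Let $\lambda_0$ be the bottom of the spectrum of $M$. Hamenstädt [7] proved that a geometrically finite manifold of infinite volume and dimension at least three satisfies $\lambda_0\geq c'/\operatorname{vol}(C_1)^2$, where $c'>0$ only depends on the dimension and the curvature bounds. On the other hand, $\lambda_0=\delta_\Gamma(2n-\delta_\Gamma)$ whenever $\delta_\Gamma\geq n$, see Corlette [3]. The result follows with $c=c'/(8n)$. ∎
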